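\documentclass{article}
\usepackage[british]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{question}[proposition]{Question}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
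\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Spa}{\mathrm{Spa}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Higgs}{\mathrm{Higgs}}
\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\FT}{\mathrm{FT}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\add}{\mathrm{add}}
\newcommand{\pr}{\mathrm{pr}}

\title{Singular Support of \'Etale Sheaves on Rigid Analytic Varieties and on the Fargues--Scholze Stack $\Bun_G$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We define the singular support of an arbitrary \'etale sheaf on a smooth $p$-adic rigid analytic variety, and on the stack $\Bun_G$ of $G$-bundles on the Fargues--Fontaine curve. On $\Bun_G$ it is a closed conical set of Higgs bundles. We prove that it lies in the global nilpotent cone if and only if every stalk has bounded depth, and that over the semistable locus it is the wave front set of $p$-adic representation theory. It detects local constancy, and Hecke operators move it by modifications of Higgs bundles. For algebraic sheaves on rigid varieties it agrees with the singular supports of Beilinson and Zhou.
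\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec_intro}

Around 1970, Mikio Sato and Lars H\"ormander attached to a generalised function the set of covectors along which it is singular. Two descendants of this idea play a role in the Langlands programme. One is the singular support of a sheaf (\cite{KS}, \cite{Bei}). The other is the wave front set of a representation, introduced by Roger Howe for Lie groups and by Daniel Heifetz for $p$-adic groups (\cite{Hei}). Each comes with a nilpotence theorem. Hecke eigensheaves on the stack of bundles on an algebraic curve have singular support in the global nilpotent cone, as G\'erard Laumon conjectured (\cite{Lau}, \cite{AGKRRV}). The wave front set of an irreducible representation of a reductive $p$-adic group is a union of nilpotent orbits (\cite{How}, \cite{HC}, \cite{Prz}).

Laurent Fargues and Peter Scholze realise representations of $p$-adic groups as sheaves on the stack $\Bun_G$ of $G$-bundles on the Fargues--Fontaine curve (\cite{FS}). This suggests that the two notions meet there. To see it one needs a microlocal theory of \'etale sheaves in $p$-adic geometry. Tong Zhou developed such a theory for Zariski-constructible sheaves on rigid analytic varieties (\cite{Zho}). His singular support is defined by vanishing cycles at classical points, and he asks for an extension to all sheaves (\cite[Remark 8.2.3]{Zho}). For $\Bun_G$ such an extension is unavoidable, as the stalks of interest are infinite-dimensional. Moreover, the natural charts of $\Bun_G$ are diamonds, with no sheaf of differentials.

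In this work, we construct a singular support in both settings. Let $K$ be a complete algebraically closed extension of $\Qp$, with tilt $C$. Let $\Lambda=\overline{\mathbf F}_\ell$, $\ell\neq p$, and fix an injection $\psi:\Qp/\Zp\to\Lambda^\times$. Let $G$ be a connected reductive group over $\Qp$, with Lie algebra $\fg$. By Weil restriction this includes groups over finite extensions of $\Qp$, and there is no condition on $p$. Put $q=p^2$.

In \S\ref{sec_banach} and \S\ref{sec_nc}, we give the basic definition. Roughly, a covector $\xi$ is \emph{non-characteristic} for $\CF$ if, for large $\lambda$, the twist of $\CF$ by $\psi(\lambda\xi)$ has no homology on balls of radius $\mathrm{const}/|\lambda|$. We show this condition is invariant under strictly differentiable submersions, including those between infinite-dimensional spaces. In \S\ref{sec_rigid}, we apply it to rigid varieties. Denote Zhou's singular support by $SS_\phi$.

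\begin{proposition}\label{prop_rigid}
Let $X$ be a smooth rigid analytic variety over $K$. Every $\CF\in D(X)$ has a closed $\Gm$-stable singular support $SS(\CF)\subseteq T^*X$ (Definition \ref{def_rigid}), and:\\
(1) $SS(\CF)$ lies in the $0$-section if and only if $\CF$ is constant on a small ball around every affinoid perfectoid family of points of $X$;\\
(2) if $\CF$ is Zariski-constructible, then $SS_\phi(\CF)\subseteq SS(\CF)$;\\
(3) if $\CF=\CG^{an}$ for a constructible complex $\CG$ on a smooth algebraic variety, then $SS(\CF)=SS_\phi(\CF)=SS(\CG)^{an}$, where $SS(\CG)$ is Beilinson's singular support.
\end{proposition}

From \S\ref{sec_higgs} on, we study $\Bun_G$. Let $\Higgs_G$ be the stack of pairs $(\CE,\theta)$, where $\CE$ is a $G$-bundle and the \emph{Higgs field} $\theta$ is a global section of $\ad(\CE)^\vee$. The \emph{global nilpotent cone} $\Nilp$ is the closed locus where all homogeneous invariant polynomials of positive degree vanish on $\theta$. Recall that the points of $\Bun_G$ are the bundles $\CE_b$, $b\in B(G)$. The stalk $\CF_b$ of a sheaf is a complex of smooth representations of a reductive $p$-adic group $G_b(\Qp)$. We say it has \emph{bounded depth} if there is one compact open subgroup whose fixed vectors generate each of its cohomology representations. If $b$ is basic, the Higgs fields on $\CE_b$ form the $\Qp$-vector space $\fg_b^*$. Here is our main result.

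\begin{theorem}\label{thm_main}
Every $\CF\in D(\Bun_G)$ has a singular support $SS(\CF)$, which is a closed $q^\ZZ$-stable subset of $|\Higgs_G|$ (Definition \ref{def_SS}). It has the following properties.\\
(1) $SS(\CF)\subseteq\Nilp$ if and only if $\CF_b$ has bounded depth for every $b$. In particular, compact objects, and sheaves with stalks of finite length, have nilpotent singular support.\\
(2) If $b$ is basic, the fibre of $SS(\CF)$ over $b$ is the wave front set $WF(\CF_b)\subseteq\fg_b^*$.\\
(3) The fibre of $SS(\CF)$ over $b$ is contained in $\{0\}$ if and only if $\CF$ is locally constant near $b$, in the sense that it becomes constant on one of the smooth charts $\widetilde\CM_b/J$ of Fargues--Scholze.\\
(4) For every Hecke operator $T_\sigma$, each point of $SS(T_\sigma\CF)$ is obtained from a point of $SS(\CF)$ by a modification of Higgs bundles bounded by $\sigma$.
\end{theorem}

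Parts (3), (2), (1) and (4) are proved in \S\ref{sec_zero}, \S\ref{sec_wf}, \S\ref{sec_nilp} and \S\ref{sec_hecke} respectively.

\begin{remark}
(1) Part (1) is a $p$-adic counterpart of the nilpotence theorem of \cite{AGKRRV}, and part (4) of a theorem of Nadler and Yun (\cite{NY}). The main content of (1) concerns the boundary of the Harder--Narasimhan strata: the wild ramification of a sheaf there contributes only nilpotent covectors.\\
(2) The definition is modelled on those of H\"ormander and Heifetz. It uses the character sheaves and Fourier transforms of Ramero (\cite{Ram}) and Ansch\"utz--Le Bras (\cite{AL}). The proof of nilpotence adapts the Moy--Prasad argument on minimal $K$-types (\cite{MP}) to the valued field at a Gauss point of the curve. The converse uses Howe's descent argument (\cite{How}).\\
(3) Higgs bundles on the Fargues--Fontaine curve have been studied by Fong (\cite{Fon}). We know of no earlier definition of singular support on $\Bun_G$.
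\end{remark}

In \S\ref{sec_open}, we list some questions that we do not settle.

\section*{Conventions}
We use the \'etale cohomology of diamonds (\cite{Sch}), and write $D(Y)$ for $D_{\text{\'et}}(Y,\Lambda)$. Functors are derived, and ``sheaf'' means an object of $D(Y)$. Constructible complexes are assumed to be defined over a finite subfield of $\Lambda$. For $f$ cohomologically smooth, $f_\natural$ denotes the left adjoint of $f^*$; it commutes with base change. All v-stacks are small and live over $\Spa\,C$. This base change does not affect $D(\Bun_G)$ (\cite[V.2.3]{FS}).

The letters $S,T$ denote affinoid perfectoid spaces over $C$. A sheaf on a space over $S$ is ``constant'' if it is pulled back from $S$. For $s\in S$, the words ``over $s$'' refer to the associated rank one geometric point $\Spa\,C_s$. The Fargues--Fontaine curve is $\CX_S=\mathcal Y_S/\varphi^\ZZ$, and $\BC(\CN)$ is the v-sheaf of global sections of a vector bundle $\CN$ on it.

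\section{Banach sheaves}\label{sec_banach}
In this section, we collect the linear algebra used later. The set-up is as in \S\ref{sec_intro}.

\begin{definition}
A \underline{Banach sheaf} over $S$ is a v-sheaf $V$ of $\Qp$-vector spaces which has a \underline{lattice}, \textit{i.e.}, a subsheaf of $\Zp$-modules $V_0$ such that $V=\cup_np^{-n}V_0$ and $V_0(T)$ is $p$-adically complete for every $T$ over $S$. We put $V_n=q^nV_0$.
\end{definition}

\begin{lemma}\label{lem_open}
Let $V,V'$ be Banach sheaves.\\
(1) A linear map $A:V\to V'$ carries $V_0$ into some $V'_k$. If $A$ is surjective, then $A(V_0)$ is a lattice. In particular, $V_0\cap\ker A$ is a lattice of $\ker A$, and any two lattices of $V$ are commensurable.\\
(2) An open subsheaf of $V$ containing the $0$-section contains some $V_n$.\\
(3) A closed linear subspace of $V$ is a Banach sheaf, with the induced lattice.
\end{lemma}

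\begin{proof}
Given $T_i=\Spa(R_i,R_i^+)$ over $S$, let $T$ be the affinoid perfectoid space with ring of integral elements $\prod_iR_i^+$. Each $T_i$ is open and closed in $T$. Sections $x_i\in V_i(T_i)$, extended by zero, sum to a section $x\in V(T)$ which vanishes outside $\cup T_i$.

(1) If no $k$ works, choose $x_i$ with $Ax_i\notin V'_{-i}$. This is impossible, because $T$ is quasi-compact and so $Ax$ lies in some $V'_{-k}$. If $A$ is surjective and $A(V_0)$ contains no $V'_k$, choose $y_i\in V'_i(T_i)$ outside $A(V_{-i})$. Their sum lifts to $V$ on a quasi-compact v-cover, which is again a contradiction.

(2) Otherwise choose $x_i$ not factoring through the open subsheaf $U$. The closed set $T-x^{-1}(U)$ meets every $T_i$. By quasi-compactness it has a point outside $\cup T_i$, where $x=0$.

(3) A convergent sequence in $V(T)$ defines a section over $T\times(\mathbf N\cup\{\infty\})$, in which $T\times\mathbf N$ is dense.
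\end{proof}

\begin{definition}
A \underline{covector} $\xi$ on $V$ is an exact sequence of Banach sheaves $0\to\Qp\to\widetilde V\to V\to0$. We denote by $\CL_\xi$ the rank one local system on $V$ associated with this $\Qp$-torsor and $\psi$. Pullback along a linear map $A$ is denoted by $\xi A$, and along multiplication by $\lambda\in\Qp$ by $\lambda\xi$.
\end{definition}

We have $\add^*\CL_\xi\simeq\CL_\xi\boxtimes\CL_\xi$. By Lemma \ref{lem_open}, $\widetilde V$ has a lattice meeting $\Qp$ in $\Zp$. Hence $\CL_\xi$ descends to $V/V_k$ for some $k$. We will use this constantly: \emph{an error in $V_{k+n}$ does not affect $\CL_{q^{-n}\xi}$}.

\begin{definition}
Let $\pi:Y\to Y'$ be a map of v-stacks. For $T\to Y'$, let $\pi_T:Y_T\to T$ be its base change. We say $\pi$ is \underline{acyclic} if $R\Gamma(T,\CG)\simeq R\Gamma(Y_T,\pi_T^*\CG)$ for all $T$ and $\CG\in D(T)$. We say $\pi$ \underline{kills} $\CF\in D(Y)$ if $RHom(\CF|_{Y_T},\pi_T^*\CG)=0$ for all $T$ and $\CG\in D(T)$. If $Y'=S$, we also say $\CF$ is \underline{killed on $Y$}.
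\end{definition}

By v-descent, both conditions are v-local on $Y'$, and remain true with any v-stack in place of $T$. The following formal consequences will be used without comment.\\
(a) The sheaves killed by $\pi$ are stable under shifts, colimits and tensoring with pullbacks from $Y'$. They are also killed by every composite $\pi'\pi$.\\
(b) Let $g$ be acyclic. Then $g^*$ is fully faithful after every base change. So $\pi$ kills $\CF$ if and only if $\pi g$ kills $g^*\CF$, and $\pi$ is acyclic if and only if $\pi g$ is.\\
(c) The closed perfectoid unit disc is acyclic. Hence so is any space which can be contracted to a section by a homotopy parametrised by this disc.

\begin{lemma}\label{lem_limit}
If $\cdots\to Y_1\to Y_0$ are qcqs acyclic surjections of v-sheaves, then $Y_\infty=\varprojlim Y_k\to Y_0$ is an acyclic surjection.
\end{lemma}

\begin{proof}
We may assume $Y_0=T$. Choose affinoid covers $T_k\to Y_k$ with $T_{k+1}$ covering $T_k\times_{Y_k}Y_{k+1}$. The v-topos is replete, so $T_\infty=\varprojlim T_k$ covers $Y_\infty$ and every $Y_k$. The terms of the \v Cech nerve of $T_\infty\to Y_k$ are quasi-compact subsheaves of those of $T_\infty\to T$. They are thus spatial diamonds (\cite[11.20]{Sch}), and their limit is the nerve of $T_\infty\to Y_\infty$. By \cite[14.9]{Sch}, $R\Gamma(Y_\infty,\CG)\simeq\varinjlim R\Gamma(Y_k,\CG)\simeq R\Gamma(T,\CG)$ for $\CG$ bounded below. Left-completeness gives the general case.
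\end{proof}

\begin{lemma}[non-stationary phase]\label{lem_phase}
Let $H$ be a v-sheaf of abelian groups over $S$, and $\CL$ a rank one local system on $H$ with $\add^*\CL\cong\CL\boxtimes\CL$. Let $\mathbf D$ be a connected, partially proper, cohomologically smooth locally spatial diamond over $C$ with a $C$-point $0$. Let $\gamma:\mathbf D_S\to H$ satisfy $\gamma(0)=0$. If $\gamma^*\CL$ is non-trivial over $s\in S$, then $\CL$ is killed on $H$ over a neighbourhood of $s$.
\end{lemma}

\begin{proof}
Put $M=\gamma^*\CL$ and $\pi:\mathbf D_S\to S$. Restricting $M\to\pi^*\pi_\natural M$ to $0$ gives a map $e:\Lambda\to\pi_\natural M$. Over $s$, the space $H^0(\pi_\natural M)$ has dual $Hom(M,\Lambda)=0$. The complex $\pi_\natural M$ is overconvergent, as $\pi$ is partially proper. So $e$ vanishes on an \'etale neighbourhood of $s$, and we may assume $e=0$. For $\CG\in D(T)$, consider
\[RHom_{H_T}(\CL,\CG)\to RHom_{\mathbf D\times H_T}(M\boxtimes\CL,\CG)\simeq RHom_{H_T}(\pi_\natural M\otimes\CL,\CG)\xrightarrow{e}RHom_{H_T}(\CL,\CG).\]
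The first map is pullback along $(a,h)\mapsto\gamma(a)+h$, and the last is restriction to $a=0$. The composite is therefore both an isomorphism and zero.
\end{proof}

\begin{lemma}\label{lem_balls}
Let $\CN$ be a vector bundle on $\CX_S$ with positive slopes, and $N=\BC(\CN)$.\\
(1) After a v-cover of $S$, $N$ has a proper acyclic lattice. It also has an open lattice which is partially proper and cohomologically smooth, with connected geometric fibres. We call the multiples of these lattices \underline{closed balls} and \underline{open balls}.\\
(2) Over a geometric point, let $\eta$ be the covector given by a non-split extension $0\to\CO\to\CN'\to\CN\to0$. Then $\CL_\eta$ is non-trivial on every large open ball.
\end{lemma}

\begin{proof}
(1) By \cite[II.3.3]{FS}, v-locally $N$ is a quotient of some $\BC(\CO(1/r))^d$ by some $\Qp^m$. No cover is needed if $S$ is a geometric point. The space $\BC(\CO(1/r))^d$ is the universal cover of a formal group, an open perfectoid polydisc (\cite[\S II.2]{FS}). In it, take an open polydisc and the canonical compactification of an affinoid polydisc, both of radius less than $1$. These are lattices, and we take their images. On geometric fibres, the second image is the quotient of an acyclic space by a compact subgroup of $\Qp^m$. It is acyclic since $\ell\ne p$.

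(2) A quotient $\CO$ of $\CN'$ would split the extension. So $\CN'$ has positive slopes, and the total space $\BC(\CN')$ of the torsor is connected. Hence $\CL_\eta$ is non-trivial on $N$, which is the increasing union of its connected open balls.
\end{proof}

The same conclusions hold for $\Ga^d$ over $K$, with polydiscs as balls. There a linear form gives a covector by pulling back $0\to\Qp\to\BC(\CO(1))\to\Ga\to0$.

\section{Non-characteristic covectors}\label{sec_nc}
In this section, we give the basic definition and prove its invariance under submersions. The set-up is as in \S\ref{sec_intro}.

\begin{definition}\label{def_nc}
Let $V$ be a Banach sheaf over $S$, and $\CF$ a sheaf on some lattice of $V$. A covector $\xi$ is \underline{non-characteristic} for $\CF$ if there are integers $c,m$ such that, for every $n\geq m$, the map $V_m\to V_m/V_n$ kills $\CF\otimes\CL_{q^{-n-c}\xi}$.
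\end{definition}

The constants $c,m$ can always be increased. By commensurability, the condition is independent of the lattice. It is stable under base change and under scaling $\xi$ by $q^\ZZ$, and it is v-local on $S$. For fixed $c,m$, the sheaves satisfying it form a localising subcategory.

Let $P,Q$ be Banach sheaves, and $\Phi$ a map from a lattice of $P$ to $Q$ with $\Phi(0)=0$. We say $\Phi$ is \emph{strictly differentiable}, with derivative a linear map $A:P\to Q$, if for each $j$ there is an $m$ such that
\[\Phi(x+y)-\Phi(x)-Ay\in Q_{n+j}\qquad\text{for all }n\geq m,\ x\in P_m,\ y\in P_n.\tag{$*$}\]
A surjection of Banach sheaves need not split, so we cannot simply straighten $\Phi$ by a change of coordinates. We compute the cohomology of its fibres instead.

\begin{proposition}\label{prop_sub}
Let $\Phi$ be strictly differentiable with surjective derivative $A$, and $N=\ker A$.\\
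(1) If $A(P_0)=Q_0$, then $\Phi(x+P_n)=\Phi(x)+Q_n$ for $n\geq m\gg0$ and $x\in P_m$.\\
Assume now that $N$ has a qcqs acyclic lattice, and let $\CF$ be a sheaf on a lattice of $Q$.\\
(2) $\CF$ is constant on some lattice if and only if $\Phi^*\CF$ is.\\
(3) A covector $\xi$ on $Q$ is non-characteristic for $\CF$ if and only if $\xi A$ is non-characteristic for $\Phi^*\CF$.\\
(4) A covector $\eta$ on $P$ is non-characteristic for $\Phi^*\CF$ if $\CL_\eta$ is killed on a lattice of $N$.
\end{proposition}

\begin{proof}
Take $Q_0=A(P_0)$ and $N_0=N\cap P_0$. Fix $j\geq1$, and $m$ as in $(*)$. For $k\geq m$, the map $\Phi$ induces a map $P_m/P_k\to Q_m/Q_k$. Put
\[Y_k=P_m/P_k\times_{Q_m/Q_k}Q_m.\]
Then $Y_m=Q_m$, and $\varprojlim Y_k=P_m$ by completeness. By $(*)$, the lifts to $Y_{k+j}$ of a point $(x,y)\in Y_k$ are the solutions $z\in P_k/P_{k+j}$ of $Az\equiv y-\Phi(x)$. So $Y_{k+j}\to Y_k$ is a torsor under $N_k/N_{k+j}$. Repleteness gives (1).

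For the rest, we may assume $N_0$ is qcqs and acyclic: shrink $P_0$ and add the given lattice of $N$ to it. Then $N_k/N_{k+j}$ is qcqs and acyclic. By Lemma \ref{lem_limit}, $P_m\to Y_n$ is an acyclic surjection for all $n\geq m$. The case $n=m$ gives (2).

(3) Put $\lambda=q^{-n-c}$. The map $Y_n\to P_m/P_n$ is the base change of $Q_m\to Q_m/Q_n$ along a surjection. So $Q_m\to Q_m/Q_n$ kills $\CF\otimes\CL_{\lambda\xi}$ if and only if $P_m\to P_m/P_n$ kills $\Phi^*\CF\otimes\Phi^*\CL_{\lambda\xi}$. Take $j$ large compared with $c$. By $(*)$, on each coset of $P_n$ the sheaves $\Phi^*\CL_{\lambda\xi}$ and $\CL_{\lambda\xi A}$ differ by a constant factor.

(4) Choose $c$ such that $\CL_\eta$ is killed on $N_{-c}$. Choose $j$ such that $\CL_{\lambda\eta}$ descends to $P/P_{n+j}$. Then $\CL_{\lambda\eta}$ is killed on $N_n$, hence on $N_n/N_{n+j}$. So it is killed by $Y_{n+j}\to Y_n$, and therefore by $P_m\to Y_n$. As $\Phi^*\CF$ is pulled back from $Y_n$, the claim follows.
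\end{proof}

Now let $W$ be $\Ga^d$, or $\BC(\CW)$ for a bundle $\CW$ of positive slopes on $\CX_C$, base changed to $S$. Its dual $W^\vee$ is $\Ga^d$, respectively the sheaf $H^1(\CW^\vee)$ of extensions of $\CW$ by $\CO$. It is separated and locally spatial, and $(W^\vee-0)/\Qp^\times$ is proper (\cite[\S II.3]{FS}). The Fourier transform $\FT:D(W)\to D(W^\vee)$ has stalks $R\Gamma_c(W,\CG\otimes\CL_\eta)$ and takes convolutions to tensor products. It is an equivalence (\cite{Ram}, \cite{AL}).

\begin{lemma}\label{lem_fourier}
Let $\CF$ be a sheaf on a lattice of $W$.\\
(1) Let $W_0$ be an open or closed ball. If $\eta$ is non-characteristic for $\CF$, there are $c,m$ such that $R\Gamma_c(W_n,\CF\otimes\CL_{q^{-k}\eta})=0$ on all geometric fibres, for all $n\geq m$ and $k\geq n+c$.\\
(2) If $\CG\in D(W)$ and $\FT(\CG)$ is supported in $\{0\}\cup\bigcup_{k\geq0}q^k\Sigma$ for a quasi-compact open $\Sigma$, then $\CG$ is constant on a lattice.\\
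(3) If every $\eta:T\to W^\vee-0$ is non-characteristic for $\CF$, then $\CF$ is constant on a lattice.
\end{lemma}

\begin{proof}
(1) Apply Definition \ref{def_nc} to an open ball $W'_0\subseteq W_0$, and put $\CF'=\CF\otimes\CL_{q^{-k}\eta}$. For $\pr:W'_n\times W_n\to W_n$ we get $\pr_\natural\add^*\CF'=0$. The dualising complex of the smooth group $W'_n$ is constant, so $\pr_!\add^*\CF'=0$. Hence $R\Gamma_c(W'_n,\Lambda)\otimes R\Gamma_c(W_n,\CF')=0$, and the first factor is non-zero.

(2) For a small closed ball $W_n$, the sheaf $\CL_\eta$ is trivial on $W_n$ for all $\eta$ in the given set. So $\Lambda_{W_n}*\CG\to\CG$ becomes an isomorphism under $\FT$, and is an isomorphism. Its source is constant on $W_n$.

(3) Choose a quasi-compact open $\Sigma\subseteq W^\vee-0$ meeting every $q^\ZZ$-orbit. By (1), applied to an affinoid cover of $\Sigma$, the extension by zero of $\CF|_{W_m}$ satisfies the hypothesis of (2) for a multiple of $\Sigma$.
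\end{proof}

\section{Rigid analytic varieties}\label{sec_rigid}
In this section, we prove Proposition \ref{prop_rigid}. It is not used later. Let $X$ be a smooth rigid analytic variety over $K$, viewed as a diamond.

Let $(x,\xi):S\to T^*X$, with $x$ landing in a chart with \'etale coordinates $z$. The inverse of $z-z(x)$ identifies a lattice of $V=\Ga^d$ with a ball around $x$, and $\xi$ gives a covector on $V$. Changes of coordinates are given by convergent power series, so they are strictly differentiable. By Proposition \ref{prop_sub}.3 with $N=0$, it makes sense to say $(x,\xi)$ is non-characteristic for $\CF\in D(X)$.

\begin{definition}\label{def_rigid}
$SS(\CF)$ is the complement of the largest $\Gm$-stable open subset $\Omega\subseteq T^*X$ such that every $S\to\Omega$ is non-characteristic for $\CF$.
\end{definition}

\begin{proof}[Proof of Proposition \ref{prop_rigid}]
(1) One direction is Lemma \ref{lem_fourier}.3. For the other, if $\xi$ is nowhere zero, then $\CL_\xi$ is killed on a lattice by Lemmas \ref{lem_phase} and \ref{lem_balls}.

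(2) Let $(x,\xi)\notin SS(\CF)$ be a classical point, and $f$ a function with $f(x)=0$ and $df(x)=\xi$. We need $\phi_f(\CF)_x=0$. If $\xi=0$, Lemma \ref{lem_fourier}.1 shows that $\CF$ vanishes at all classical points near $x$. Otherwise take $f$ as the first coordinate, and let $V_n$ be a small closed ball. The family $a\xi$, $|q|\leq|a|\leq1$, is non-characteristic. By Lemma \ref{lem_fourier}, the sheaf $f_*(\CF|_{V_n})$ has Fourier transform of bounded support, so it is constant near $0$. As $\CF$ is overconvergent, we may replace $V_n$ by the affinoid polydisc $U_n$. Vanishing cycles commute with qcqs pushforward (\cite[Lemma 2.4]{Zho}), so $R\Gamma(U_n\cap f^{-1}(0),\phi_f(\CF))=0$. Now let $n\to\infty$.

(3) By (2) and \cite[Lemma 8.10]{Zho}, it suffices to show $SS(\CF)\subseteq SS(\CG)^{an}$. This is clear away from the support of $\CF$. Choose algebraic coordinates $z$, and let $\Omega$ be the complement of $SS(\CG)$ and the $0$-section. The map $g:\Omega\to\Ga\times V^\vee$, $(y,\eta)\mapsto(\langle\eta,z(y)\rangle,\eta)$, is transversal to the pullback of $SS(\CG)$. So it is universally locally acyclic for the pullback of $\CG$ (\cite{Bei}, \cite[6.6]{LZ}), and so is $g^{an}$ (\cite[\S IV.2]{FS}).

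Let $(x,\xi):S\to\Omega^{an}$, and use affinoid polydiscs as lattices. For large $m$, the product $U=(x+V_m)\times(\xi+V_m^\vee)$ is a quasi-compact open in $\Omega^{an}\times S$. Thus $g_!(\CF|_U)$ is constructible (\cite[IV.2.1]{FS}), with bounded support. Isomorphisms of constructible complexes spread out from a limit (\cite[\S20]{Sch}), so it is invariant under translation by a small disc in $\Ga$. It follows that $\FT(\CF|_{x+V_m})$ vanishes on $q^{-k}(\xi+V_m^\vee)$ for large $k$.

By Lemma \ref{lem_phase}, $\FT(\Lambda_{V_n})$ is supported in $V^\vee_{-n-c_0}$ for a fixed $c_0$. So for large $c$ and all $n\geq m$, the convolution $\Lambda_{V_n}*(\CF|_{x+V_m}\otimes\CL_{q^{-n-c}\xi})$ has zero Fourier transform, and is zero. As $V_n$ is smooth, this says that $(x,\xi)$ is non-characteristic.
\end{proof}

\section{Higgs fields as covectors}\label{sec_higgs}
In this section, we define the singular support on $\Bun_G$. We cut the curve along a circle and deform a bundle by regluing it. A Higgs field pairs with such a deformation through a residue.

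Fix a pseudo-uniformiser $\varpi\in C$, and normalise spectral norms by $|\varpi|=1/p$. Let $I_S=\{|p|^p\leq|[\varpi]|\leq|p|\}\subseteq\mathcal Y_S$, with boundary circle $Z_S=\{|[\varpi]|=|p|\}$. The curve $\CX_S$ is obtained by gluing the two boundary circles of $I_S$ along $\varphi$ (\cite[\S II.1]{FS}). The rings $B(S)=\CO(Z_S)$ and $B_I(S)=\CO(I_S)$ contain the finite sums $\sum[a_n]p^n$ as dense subsets. Their norms are, respectively,
\[\Big|\sum[a_n]p^n\Big|=\max_n|a_n|p^{-n},\qquad\|x\|=\max(|x|,|\varphi x|).\]
Over a geometric point, $|\cdot|$ is multiplicative. The unit balls $B^\circ,B_I^\circ$ are lattices. Modules over them are acyclic, by the homotopy $(a,v)\mapsto[a]v$. Put $\delta=\varphi-1:B_I\to B$. Its kernel is $\Qp$.

\begin{lemma}\label{lem_res}
(1) Every $f\in B(S)$ is v-locally of the form $\delta x$ with $\|x\|\leq|f|$. So $\delta$ defines a covector $\Res$ on $B$, and $\CL_\Res$ is trivial on $\{|f|<p\}$.\\
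(2) Over a geometric point, let $|f|>p$. There is an integer power $\beta$ of $p/[\varpi]$ such that the pullback of $\CL_\Res$ along $a\mapsto[a]\beta f$ is non-trivial on the open unit disc.
\end{lemma}

\begin{proof}
(1) For any function $a$, the equation $y^p-y=a$ has, on a finite \'etale cover, a solution with $\max(|y|,|y|^p)\leq|a|$. If $|a|<1$ take $y=-\sum_ka^{p^k}$, and otherwise take any solution. By homogeneity of Witt vector addition, $|\delta[y]-[a]|\leq|a|/p$. Apply this to each term of a finite sum approximating $f$. We get $x$ with $\|x\|\leq|f|$ and $|f-\delta x|\leq|f|/p$. Iterate. For $|f|<p$, the solutions with $\|x\|<p$ form a $\Zp$-torsor, which trivialises $\CL_\Res$.

(2) Up to an error of norm less than $p$, we have $f=\sum[f_n]p^n$, a finite sum. Note $|\beta|=1$. After multiplying by a suitable $\beta$, the term $n=-1$ has maximal norm, so $|f_{-1}|>1$. Restrict to the closed disc $a=a'/f_{-1}$, $|a'|\leq1$. Then $[a]f$ is a sum of terms $[a_n]p^n$ with $|a_n|\leq p^{n+1}$ and $a_{-1}=a'$. We treat the terms separately.

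For $n\leq-2$, the term is $\delta(-p^n\sum_k[a_n^{p^k}])$. For $n\geq0$, it differs from $\delta([a_n^{1/p}]p^n)$ by an element of norm less than $p$. These terms give trivial local systems. For $n=-1$, a solution of $y^p-y=a'$ gives the approximate preimage $[y]/p$. Replacing $y$ by $y+1$ changes it by $1/p$ modulo $B_I^\circ$. So we obtain the Artin--Schreier sheaf of $a'$, which is non-trivial.
\end{proof}

Let $\CE$ be a $G$-bundle on $\CX_S$, and $\CA=\ad(\CE)$. The sections over the annulus and over the circle form Banach sheaves $\CA(I)$ and $V=\CA(Z)$. The complex $\delta:\CA(I)\to\CA(Z)$ computes the cohomology of $\CA$. Choose lattices which are modules over $B_I^\circ$ and $B^\circ$. Take them small enough that the exponential and Campbell--Hausdorff series converge, with
\[\log(e^ue^v)-u-v\in V_{m+n}\qquad(u\in V_m,\ v\in V_n,\ m,n\geq0),\]
and likewise for $\CA(I)$. For $u\in V_0$, let $\CE_u$ be the bundle obtained from $\CE|_I$ by gluing with $e^u\varphi$ in place of $\varphi$. This defines a map $a:V_0\to\Bun_G$. If $e^{u'}=e^{-h}e^ue^{\varphi h}$ with $h\in\CA(I)$, then $e^{-h}$ is an isomorphism $\CE_u\to\CE_{u'}$.

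Every $\theta\in\CA^\vee(Z_S)$, in particular every Higgs field, is a linear map $V\to B$. Pulling back $\Res$ gives a covector, whose local system we denote by $\CL_\theta$.

\begin{definition}\label{def_SS}
Let $\CF\in D(\Bun_G)$. We say $(\CE,\theta)$ is \underline{non-characteristic} if this covector is non-characteristic for $a^*\CF$. The \underline{singular support} $SS(\CF)$ is the complement of the largest open substack $\Omega\subseteq\Higgs_G$ such that every $S\to\Omega$ is non-characteristic.
\end{definition}

By Lemma \ref{lem_open}.2, the singular support is local on $\Bun_G$. In a distinguished triangle, the singular support of each term lies in the union of the other two.

We now pass to finite-dimensional charts. Two sections of $\CO(k)$ without common zeros give an exact sequence
\[0\to\CA\to\CN=\CA(k)^2\to\CW=\CA(2k)\to0.\]
Take $k$ so large that $\CN$ and $\CW$ have positive slopes, and put $N=\BC(\CN)$, $W=\BC(\CW)$. Choose a splitting $t:\CW\to\CN$ over the annulus. Define $w:W\to V$ by $w(u)=\delta(tu)$, and put $\CF_W=w^*a^*\CF$. Pushing out the sequence along a Higgs field $\theta:\CA\to\CO$ gives a covector $\eta_\theta$ on $W$. Its total space is $\{(u,y):\delta y=\theta(w(u))\}$, so $\CL_{\eta_\theta}\simeq w^*\CL_\theta$.

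\begin{proposition}\label{prop_chart}
(1) A Higgs field $\theta$ is non-characteristic for $\CF$ if and only if $\eta_\theta$ is non-characteristic for $\CF_W$.\\
(2) A covector $\eta$ on $W$ is non-characteristic for $\CF_W$ if the pullback of $\CL_\eta$ to $N$ is killed on a lattice.\\
(3) An element $\theta\in\CA^\vee(Z_S)$ is non-characteristic for $\CF$ if $\delta^*\CL_\theta$ is killed on a lattice of $\CA(I)$.\\
(4) $\CF_W$ is constant on a lattice if and only if $a^*\CF$ is.\\
(5) $SS(\CF)$ does not depend on $\varpi$.
\end{proposition}

\begin{proof}
Put $P=\CA(I)\oplus W$ and $\Phi(h,u)=\log(e^{-h}e^{w(u)}e^{\varphi h})$. This map is strictly differentiable, with derivative $A(h,u)=\delta(h+tu)$. The derivative is surjective since $H^1(\CN)$ vanishes v-locally, and $(h,u)\mapsto h+tu$ identifies its kernel with $N$. So Proposition \ref{prop_sub} applies, by Lemma \ref{lem_balls}.

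We have $\Phi^*a^*\CF\simeq\pr_W^*\CF_W$. The lattices $\CA(I)_n$ are acyclic. So $\eta$ is non-characteristic for $\CF_W$ if and only if $\eta\,\pr_W$ is non-characteristic for $\Phi^*a^*\CF$. Now (2) and (4) follow from Proposition \ref{prop_sub}.4 and \ref{prop_sub}.2.

Next, $A^*\CL_\theta\simeq\delta^*\CL_\theta\boxtimes w^*\CL_\theta$. For a Higgs field, the first factor is trivial because $\theta(\delta h)=\delta(\theta(h))$. Proposition \ref{prop_sub}.3 then gives (1). In (3), $A^*\CL_{q^{-n-c}\theta}$ is killed by the quotient of $P_m$ by $\CA(I)_n$ for suitable $c$, and $\Phi^*a^*\CF$ descends to this quotient. Apply Proposition \ref{prop_sub}.3 again.

For (5), replacing $\varpi$ by $\varpi^p$ only translates the circle by $\varphi$. So we may assume the second circle lies in $I$. Choose $t$ over the union of the two annuli. Then $\delta(tu)$ is defined on the whole region between the two circles, and regluing by its exponential along either circle gives the same bundle. Thus $\CF_W$ and $\eta_\theta$ are the same for both choices. Apply (1).
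\end{proof}

Let $H_b$ be the sheaf of Higgs fields on $\CE_b$ over $\Spa\,C$. It is the product of $\fg_b^*$ with the space of sections of a bundle of positive slopes. In particular, $H_b\to\Spa\,C$ is universally open.

\begin{lemma}\label{lem_spread}
Let $H'\subseteq H_b$ be an open subspace such that every $T\to H'$ is non-characteristic.\\
(1) Let $S$ be strictly totally disconnected, $\CE$ a bundle on $\CX_S$, and $\theta\in\ad(\CE)^\vee(Z_S)$. Suppose that, on the localisation of $S$ at $s$, the pair $(\CE,\theta)$ is isomorphic to $(\CE_b,\theta_0)$ with $\theta_0\in H'$. Then $(\CE,\theta)$ is non-characteristic on a neighbourhood of $s$.\\
(2) If $H'$ is stable under $\mathrm{Aut}(\CE_b)$, then its image is disjoint from $SS(\CF)$.
\end{lemma}

\begin{proof}
(1) We may assume $H'$ is quasi-compact, and so non-characteristic with fixed constants $c,m$. Let $k$ be large compared with them. The isomorphisms $\CE_b|_I\to\CE|_I$ form a smooth affine scheme over $B_I(S)$. By \cite[5.4.21]{GR}, the given one can be approximated arbitrarily well by isomorphisms defined near $s$. Norms in $B$ vary continuously on $S$. So, after shrinking $S$, we may assume that $\CE=(\CE_b)_u$ with $u\in V_k(S)$, and that $|\theta-\theta_0|<q^{-k}$ over $s$.

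The locus of $\theta_1$ in $S\times H'$ with $|\theta-\theta_1|<q^{-k}$ is open. It therefore covers a neighbourhood of $s$. So we may assume such a $\theta_1\in H'(S)$ exists. We have $\CE_v=(\CE_b)_{\log(e^ve^u)}$. The map $v\mapsto\log(e^ve^u)$ permutes the cosets of $V_n$ in $V_k$, and on each coset it is a translation modulo $V_{n+k}$. As $k\gg c$, neither this error nor $\theta-\theta_1$ affects the twist by $\CL_{q^{-n-c}\theta_1}$ on a coset, up to a constant factor. Hence $(\CE,\theta)$ is non-characteristic with constants $c,k$.

(2) The stack $\Higgs_G$ is representable in locally spatial diamonds over the Artin v-stack $\Bun_G$. By \cite[11.24]{Sch}, it is covered by universally open maps from strictly totally disconnected spaces. Apply (1) to these, and take the images of the resulting neighbourhoods.
\end{proof}

\section{Locally constant sheaves}\label{sec_zero}
In this section, we prove Theorem \ref{thm_main}.3. It shows that the Higgs fields are all the covectors one needs.

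We first recall some facts from \cite[\S\S V.2--V.4]{FS}. The bundle $\CE_b$ is graded by slopes, so $\CA=\ad(\CE_b)=\oplus_\mu\CA^\mu$ with $\CA^0=\fg_b\otimes\CO$. The stack $\CM_b$ classifies bundles with a filtration, ordered oppositely to the Harder--Narasimhan filtration, whose associated graded is locally isomorphic to $\CE_b$. Trivialising the associated graded gives a $G_b(\Qp)$-torsor $\widetilde\CM_b\to\CM_b$.

For $J\subseteq G_b(\Qp)$ open and pro-$p$, the map $f_{b,J}:\widetilde\CM_b/J\to\Bun_G$ is cohomologically smooth. Its image is the finite open set $U_b$ of generisations of $b$. The preimage of the stratum $\Bun_G^b$ is the locus where the filtration splits. We have $R\Gamma(\widetilde\CM_b,\CF)\simeq\CF_b$, and the objects $f_{b,J\natural}\Lambda$ are compact generators of $D(\Bun_G)$.

Fix a $\Zp$-lattice $\fj\subseteq\fg_b$ with $[\fj,\fj]\subseteq q\fj$. Put $\fj_n=q^n\fj$ and, for large $n$, $J_n=\exp(\fj_n)$. From now on, write
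\[\Phi(h)=\log(e^{-h}e^{\varphi h})\qquad(h\in\CA(I)).\]
By Lemma \ref{lem_res}.1 and Proposition \ref{prop_sub}.1, for large $n$,
\[\Phi:\fj_n\otimes B_I^\circ\to\fj_n\otimes B^\circ\text{ is a }J_n\text{-torsor.}\tag{L}\]

\begin{proof}[Proof of Theorem \ref{thm_main}.3]
Use the charts of \S\ref{sec_higgs} for $\CE=\CE_b$. We show that both conditions are equivalent to: $a^*\CF$ is constant on a lattice.

\underline{Step 1}. Suppose $a^*\CF$ is constant on a lattice. If $\theta$ is nowhere zero, then $\CL_\theta$ is killed on a lattice, by Lemmas \ref{lem_res}.2 and \ref{lem_phase}. So $\theta$ is non-characteristic. By Lemma \ref{lem_spread}.2, $H_b-0$ is disjoint from $SS(\CF)$.

\underline{Step 2}. Suppose $H_b-0$ is disjoint from $SS(\CF)$. By Proposition \ref{prop_chart}.4 and Lemma \ref{lem_fourier}.3, it suffices to show that every $\eta:S\to W^\vee-0$ is non-characteristic for $\CF_W$. We may assume $S$ is strictly totally disconnected, and work near a point $s$. There is an exact sequence $0\to H_b\to W^\vee\to N^\vee$, whose first map is $\theta\mapsto\eta_\theta$.

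If $\eta$ has non-zero image in $N^\vee$ over $s$, we conclude by Lemma \ref{lem_balls}.2, Lemma \ref{lem_phase} and Proposition \ref{prop_chart}.2.

Otherwise $\eta=\eta_{\theta_0}$ at $s$, with $\theta_0\neq0$. Let $H'\subseteq H_b-0$ be a quasi-compact open containing $\theta_0$. By Proposition \ref{prop_chart}.1, the family $\eta_{\theta_1}$, $\theta_1\in H'$, is non-characteristic with some constants $c,m$. Choose an open neighbourhood $U$ of $0$ in $W^\vee$ such that $\CL_\epsilon$ is trivial on $W_{-c}$ for $\epsilon\in U$. A small multiple of any quasi-compact neighbourhood will do. The locus in $S\times H'$ where $\eta-\eta_{\theta_1}\in U$ is open, so it covers a neighbourhood of $s$. There $\eta$ is non-characteristic with the same constants.

\underline{Step 3}. Suppose $f_{b,J}^*\CF$ is constant. By (L), the restriction of $a$ to a small lattice of $\CA^{\leq0}(Z)$ lifts to $\widetilde\CM_b/J$. So $a^*\CF$ is constant there. Consider the map
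\[\CA^{>0}(I)\oplus\CA^{\leq0}(Z)\to V,\qquad(h,v)\mapsto\log(e^{-h}e^ve^{\varphi h}).\]
Its derivative is surjective, with kernel $\BC(\CA^{>0})$. By Proposition \ref{prop_sub}.2, $a^*\CF$ is constant on a lattice.

\underline{Step 4}. Suppose $a^*\CF$ is constant on a lattice. The total space of (L) is acyclic. So the map $\fj_n\otimes B^\circ\to[*/J_n]$ is acyclic, and $J_n$ acts trivially on $\CF_b$ for large $n$.

On $\widetilde\CM_b$ there is a canonical $G_b(\Qp)$-equivariant map from the constant sheaf $\CF_b$ to $\CF$. Pull it back along $\CA^{<0}(Z)\to\widetilde\CM_b$, $u\mapsto\CE_u$. On a small acyclic lattice we get a map of constant sheaves which is an isomorphism at $0$, hence on the whole lattice. Filtrations split over the annulus, so $\CA^{<0}(Z)\to\widetilde\CM_b$ is surjective. The centre of $G_b(\Qp)$ contracts $\CA^{<0}(Z)$ into any lattice, through the slope cocharacter. So the map is an isomorphism everywhere, and $f_{b,J_n}^*\CF$ is constant.
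\end{proof}

\section{Wave front sets}\label{sec_wf}
In this section, we prove Theorem \ref{thm_main}.2. We keep the notation of \S\ref{sec_zero}. For $\theta\in\fg_b^*$, $c\in\ZZ$ and $n$ large, the formula
\[\chi_{\theta,c,n}(e^z)=\psi(q^{-n-c}\theta(z))\]
defines a character of $J_n$.

\begin{definition}
Let $\pi$ be a complex of smooth representations of $G_b(\Qp)$. Its \underline{wave front set} $WF(\pi)$ consists of those $\theta\in\fg_b^*$ such that, for every $c$, the character $\chi_{\theta,c,n}$ occurs in $H^*(\pi)$ for infinitely many $n$.
\end{definition}

This set is closed. It is independent of $\fj$, and hence stable under $G_b(\Qp)$.

\begin{remark}
This is the usual notion. For an irreducible representation in characteristic $0$, the local character expansion (\cite{How}, \cite{HC}) shows that the multiplicity of $\chi_{\theta,c,n}$ for large $n$ is
\[\sum_Oc_O\,q^{(n+c)\dim O/2}\mu_O(\theta+q^c\fj^\vee),\]
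where $O$ ranges over nilpotent orbits and $\fj^\vee$ is the dual lattice. So one obtains the closure of the union of the orbits with $c_O\neq0$, which is Heifetz's wave front set (\cite{Prz}). For integral $\ell$-adic representations, the multiplicities do not change on reduction modulo $\ell$. We scale by $q=p^2$ because squares preserve rational nilpotent orbits.
\end{remark}

Choose graded lattices in $\CA(I)$ and $V$, with degree $0$ parts $\fj\otimes B_I^\circ$ and $\fj\otimes B^\circ$. View $\theta\in\fg_b^*$ as a Higgs field on $\CE_b$.

\begin{lemma}\label{lem_type}
Fix $\theta$ and $c$. Let $n\geq m\gg0$, $\lambda=q^{-n-c}$ and $h_0\in\CA(I)_m(T)$. Then, v-locally on $T$, the restriction of $a^*\CF\otimes\CL_{\lambda\theta}$ to $\Phi(h_0+\CA(I)_n)$ is the sheaf associated with $\CF_b\otimes\chi_{\theta,c,n}^{-1}$ by a $J_n$-torsor. If $b$ is basic, this torsor is $h_0+\CA(I)_n$.
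\end{lemma}

\begin{proof}
The fibres of $\Phi$ on $h_0+\CA(I)_n$ are the orbits of $e^h\mapsto e^ze^h$, for $z\in H^0(\CA)\cap\CA(I)_n$. The group of these $e^z$ maps to $J_n\subseteq G_b(\Qp)$, which gives the torsor. The isomorphisms $e^{-h}:\CE_b\to\CE_{\Phi(h)}$ identify $a^*\CF$ with the sheaf associated with $\CF_b$.

Choose $x_0$ with $\delta x_0=\lambda\theta(\Phi(h_0)-\delta h_0)$, and put $x(h)=\lambda\theta(h)+x_0$. By $(*)$, we have $\delta x(h)\equiv\lambda\theta(\Phi(h))$ modulo $B^\circ$. So $x(h)$ trivialises $\Phi^*\CL_{\lambda\theta}$, by Lemma \ref{lem_res}.1. Under $e^z$, the element $x(h)$ changes by $\lambda\theta(z)\in\Qp$ modulo $B_I^\circ$, while $e^{-h}$ is multiplied on the right by $e^{-z}$. This gives the character $\chi_{\theta,c,n}^{-1}$.
\end{proof}

\begin{proposition}\label{prop_wf}
If $\CF$ vanishes on $U_b-\{b\}$, then $WF(\CF_b)\subseteq SS(\CF)$.
\end{proposition}

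\begin{proof}
Suppose $\theta\in WF(\CF_b)$ is non-characteristic. Let $W_0$ be a closed ball with $w(W_0)\subseteq V_{c_0}$, where $c_0$ is as in Lemma \ref{lem_orbit} below. By Proposition \ref{prop_chart}.1 and Lemma \ref{lem_fourier}.1, there is a $c$ such that
\[R\Gamma(W_n,\CF_W\otimes w^*\CL_{q^{-n-c}\theta})=0\qquad\text{for large }n.\]
For large $n$, the ball $W_n$ maps to $U_b$. So this sheaf is supported on the closed subspace $Y\subseteq W_n$ lying over $\Bun_G^b$, which contains $0$. By Lemma \ref{lem_orbit}, $w(Y)\subseteq\Phi(\CA(I)_n)$. By Lemma \ref{lem_type}, the sheaf on $Y$ is associated with $\CF_b\otimes\chi_{\theta,c,n}^{-1}$. Representations of $J_n$ are semisimple, so for infinitely many $n$ it has a shift of $\Lambda_Y$ as a direct summand. This contradicts the vanishing.
\end{proof}

\begin{lemma}\label{lem_orbit}
There is a $c_0$ such that, for large $n$, every $u\in V_{n+c_0}(T)$ with $\CE_u\in\Bun_G^b(T)$ lies in the subsheaf $\Phi(\CA(I)_n)$.
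\end{lemma}

\begin{proof}
Let $u\in V_n$, and say an element has \emph{size $n$} if it lies in the $(n-k)$-th lattice, with $k$ independent of $n$ and $u$. The map $\delta$ is surjective on $\CA^{\geq0}$. By Proposition \ref{prop_sub}.1, v-locally $e^u=e^{-h}e^ve^{\varphi h}$ with $h\in\CA^{\geq0}(I)$ and $v\in\CA^{<0}(Z)$ of size $n$.

Now $\CE_v$ is a point of $\widetilde\CM_b$ over $\Bun_G^b$, so its filtration splits. That is, $v=\Phi(h')$ with $h'\in\CA^{<0}(I)$. For $\mu<0$, the map $\delta:\CA^\mu(I)\to\CA^\mu(Z)$ is injective. Its image is closed, because $H^1(\CA^\mu)$ is separated. By Lemma \ref{lem_open}, its inverse is bounded on the image. The element $\delta h'^\mu-v^\mu$ is a Lie polynomial, without constant term, in the $h'^\nu$ and $\varphi h'^\nu$ with $\mu<\nu<0$. By descending induction on $\mu$, $h'$ has size $n$. Finally, $u=\Phi(\log(e^{h'}e^h))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}.2]
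Here $U_b=\{b\}$, so Proposition \ref{prop_wf} gives one inclusion. Let $\theta\notin WF(\CF_b)$, and choose $c$ such that $\rho=\CF_b\otimes\chi_{\theta,c,n}^{-1}$ has no $J_n$-invariants for large $n$. By Proposition \ref{prop_sub}.1, every coset of $V_n$ in $V_m$ is v-locally of the form $\Phi(h_0+\CA(I)_n)$. The torsor of Lemma \ref{lem_type} defines an acyclic map from this coset to $[T/J_n]$, and $[T/J_n]\to T$ kills $\rho$. So $\theta$ is non-characteristic. The same constants work on a neighbourhood of $\theta$ in $\fg_b^*$. Apply Lemma \ref{lem_spread}.2 to the complement of $WF(\CF_b)$.
\end{proof}

\section{The global nilpotent cone}\label{sec_nilp}
In this section, we prove Theorem \ref{thm_main}.1. The main step concerns the compact generators. The maps $f_{b,J}$ are not quasi-compact, so we need an estimate that is uniform over all filtrations of a bundle, however degenerate.

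\begin{proposition}\label{prop_gen}
Let $J=\exp(\fj)$, with $\fj$ so small that (L) holds for $n=0$. Then every $(\CE,\theta):S\to\Higgs_G-\Nilp$ is non-characteristic for $f_{b,J\natural}\Lambda$.
\end{proposition}

\begin{proof}
Let $\CA=\ad(\CE)$ and $V=\CA(Z)$. Embed $V$ as a direct summand of $B^r$, so that $V_0=V\cap(B^\circ)^r$. Let $F_1,\dots,F_d$ be homogeneous generators, of positive degree, of the invariant polynomials on $\fg^*$. Each $F_i(\theta)$ is a continuous function $|S|\to\Qp$. So there is an $\epsilon>0$ with $\max_i|F_i(\theta)|\geq\epsilon$ everywhere on $S$.

Put $Y=V_m\times_{\Bun_G}\widetilde\CM_b/J$ and $\lambda=q^{-n-c}$. By adjunction and base change, it suffices to show that $Y\to V_m/V_n$ kills $\CL_{\lambda\theta}$, for $n\geq m\gg c\gg0$.

\underline{Step 1}. We fibre $Y$ by groups. A point of $Y$ is a triple $(u,\mathrm{Fil},\iota)$, where $u\in V_m$, $\mathrm{Fil}$ is a filtration of $\CE_u$, and $\iota:\CE_b\to\mathrm{gr}\,\CE_u$ is a graded isomorphism modulo $J$. Restrict $\mathrm{Fil}$ and $\iota$ to the annulus, where $\CE_u|_I=\CE|_I$. Call two triples equivalent if $u'\equiv u$ modulo $V_n$, the filtrations agree on $I$, and $\iota'\in\iota\cdot\exp(\fj\otimes B_I^\circ)$. Let $\overline Y$ be the quotient sheaf. It maps to $V_m/V_n$, so it suffices to show $Y\to\overline Y$ kills $\CL_{\lambda\theta}$.

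Fix a triple over a strictly totally disconnected $T$. Let $\fp\subseteq\CA|_I$ be the parabolic subalgebra preserving $\mathrm{Fil}$. Via $\iota$, we have a projection $\fp\to\fg_b\otimes\CO$, written $v\mapsto\bar v$. For an equivalent triple, $e^{u'}=e^ve^u$ with $v\in V_n$. Both gluings preserve $\mathrm{Fil}$, so $v\in\fp(Z)$. Write $\iota'=\iota e^{-h}$. Compatibility of $\iota'$ with the gluing says exactly that $\bar v=\Phi(h)$. By (L), the fibre of $Y\to\overline Y$ through our triple is therefore
\[H=\{v\in V_n\cap\fp(Z):\bar v\in\fj\otimes B^\circ\}.\]
As $u'\equiv u+v$ modulo $V_{m+n}$, the sheaf on this fibre is $\CL_{\lambda\theta}|_H$, up to a constant factor.

\underline{Step 2}. We claim that over each $t\in T$ there is a $v\in qH$ with $|\lambda\theta(v)|>p$. Granting this, approximate $v$ by a section of $\fp(Z_T)$. Near $t$ it lies in $H$, and the inequality over $t$ persists. As $H$ is a $B^\circ$-module, the disc $a\mapsto[a]\beta v$ of Lemma \ref{lem_res}.2 lies in $H$. By Lemma \ref{lem_phase}, $\CL_{\lambda\theta}$ is killed on $H$ near $t$, as required.

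\underline{Step 3}. We prove the claim. Suppose it fails at $t$. Let $\mathcal K$ be the fraction field of $B(C_t)$, with valuation ring $\CO_{\mathcal K}$. Embed $\fp_{\mathcal K}$ in $\mathcal K^r\oplus(\fg_b\otimes\mathcal K)$ by $v\mapsto(v,\bar v)$, and consider the free module
\[\Gamma=q^n\CO_{\mathcal K}^r\oplus(\fj\otimes\CO_{\mathcal K}).\]
Denominators in $\mathcal K$ can be cleared by elements of $B(C_t)$ of norm $1$. So the failure of the claim gives $|\lambda\theta|\leq p^3$ on $\fp_{\mathcal K}\cap\Gamma$. This submodule is saturated, hence a direct summand of $\Gamma$. So $\lambda\theta$ extends from it to $\Gamma$ with the same bound. We obtain linear forms $\alpha$ on $\CA_{\mathcal K}$ and $\tau$ on $\fg_b\otimes\mathcal K$ such that
\[\theta(v)=\alpha(v)+\tau(\bar v)\quad(v\in\fp_{\mathcal K}),\qquad|\alpha|\leq p^3q^{-c},\qquad|\tau|\leq p^3q^{-n-c}.\]
The norms here are taken with respect to $V_0$ and $\fj$. They do not involve the filtration.

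The form $\theta-\alpha$ vanishes on the nilradical of $\fp_{\mathcal K}$ and induces $\tau$ on the Levi quotient. Split the filtration over $\mathcal K$, which identifies $\CE$ with $\CE_b$, and contract by the slope cocharacter. This gives $F_i(\theta-\alpha)=F_i(\tau)$, where on the right $F_i$ is restricted to a fixed polynomial on $\fg_b^*$. Hence
\[|F_i(\theta)|\leq\max\big(|F_i(\theta)-F_i(\theta-\alpha)|,\,|F_i(\tau)|\big)\leq C_1q^{-c},\]
where $C_1$ depends only on $(\CE,\theta)$, the embedding of $V$, $b$ and $\fj$. For $c$ large this is less than $\epsilon$, a contradiction.
\end{proof}

For the converse we use the following form of Howe's descent argument.

\begin{lemma}\label{lem_howe}
If $WF(\pi)$ consists of nilpotent elements, then $\pi$ has bounded depth.
\end{lemma}

\begin{proof}
By Jacobson--Morozov, the $G_b(\Qp)$-orbit of a nilpotent element has $0$ in its closure. So the compact set $\fj^\vee$ is covered by finitely many open sets of two kinds:\\
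(i) sets carried into $q\fj^\vee$ by one element $g\in G_b(\Qp)$;\\
(ii) cosets $\theta_0+q^c\fj^\vee$ such that $\chi_{\theta_0,c,n}$ does not occur in $H^*(\pi)$ for large $n$.\\
Choose $j\geq1$ at least as large as all these $c$, and such that $g^{-1}J_{n-1}g\subseteq J_{n-j}$ for all these $g$ and large $n$.

For large $n$, the group $J_{n-j}/J_n$ is abelian, with characters $e^z\mapsto\psi(q^{-n}\theta(z))$, $\theta\in\fj^\vee$. Let $v\in H^i(\pi)^{J_n}$ be a non-zero eigenvector, with parameter $\theta$. Restricting to $J_{n-c}$ shows that $\theta$ lies in no set of kind (ii). So it lies in a set of kind (i), and then $gv$ is fixed by $J_{n-1}$. Thus, for $n$ beyond a bound $n_0$ independent of $i$, the $J_n$-fixed vectors lie in the subrepresentation generated by the $J_{n-1}$-fixed vectors. By induction, $H^i(\pi)$ is generated by its $J_{n_0}$-fixed vectors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}.1]
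Suppose every $\CF_b$ has bounded depth. The category of smooth representations of $G_b(\Qp)$ is the product of its subcategories of fixed depth, and each has a finitely generated projective generator (\cite[II.5]{Vig}, \cite[Appendix A]{Dat}). The complex $\CF_b$ lies in finitely many factors. So it lies in the localising subcategory generated by one compact object. The extension by zero of this object to $\Bun_G$ is compact (\cite[V.4.1]{FS}).

The question is local, so we may assume $\CF$ has finitely many non-zero stalks. Then $\CF$ lies in the localising subcategory generated by finitely many $f_{b,J\natural}\Lambda$, with $J$ as in Proposition \ref{prop_gen}. For a given $S\to\Higgs_G-\Nilp$, choose constants $c,m$ which work for all these generators. They also work for $\CF$. So $SS(\CF)\subseteq\Nilp$.

Conversely, suppose $SS(\CF)\subseteq\Nilp$. We show $\CF_b$ has bounded depth by induction on the cardinality of $U_b$. Let $j$ be the inclusion of the open set $U_b-\{b\}$. By induction and the first part, $SS(j_!j^*\CF)\subseteq\Nilp$. So the cone $\CF'$ of $j_!j^*\CF\to\CF$ has nilpotent singular support. It vanishes on $U_b-\{b\}$, and $\CF'_b=\CF_b$. By Proposition \ref{prop_wf}, $WF(\CF_b)$ is nilpotent. Apply Lemma \ref{lem_howe}.
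\end{proof}

\section{Hecke operators}\label{sec_hecke}
In this section, we prove Theorem \ref{thm_main}.4. Let $x$ be a classical point of $\CX_C$ defined by a degree one divisor, and $\sigma$ a finite-dimensional representation of the dual group. The Hecke operator at $x$ is
\[T_\sigma\CF=h_{2!}(h_1^*\CF\otimes\CS_\sigma)\]
(\cite[\S IX.2]{FS}). Here $h_1,h_2:\Hk\to\Bun_G$ is a bounded Hecke correspondence, and the Satake sheaf $\CS_\sigma$ is universally locally acyclic over $h_2$. We take $\Hk$ to be the support of $\CS_\sigma$, and call its points \emph{modifications bounded by $\sigma$}. The map $h_2$ is proper and representable in spatial diamonds. By Proposition \ref{prop_chart}.5, we may assume the circle $Z$ avoids $x$.

Given a modification $\CE'\dashrightarrow\CE$, a Higgs field $\theta$ on $\CE$ becomes a section of $\ad(\CE')^\vee$ which is meromorphic at $x$. If it has no pole, we call $(\CE,\theta)$ a modification of the Higgs bundle $(\CE',\theta)$. This is a closed condition.

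\begin{lemma}\label{lem_pole}
Let $S$ be strictly totally disconnected, and $\theta$ a section of $\CA^\vee=\ad(\CE)^\vee$ which is regular away from $x$ and meromorphic at $x$. If $\theta$ has a pole over $s$, then near $s$ it is non-characteristic for every $\CF$.
\end{lemma}

\begin{proof}
First work over $s$. Choose $h\in\CA(I)$ such that $f=\theta(h)$ has a simple pole at $x$. Consider the map $\BC(\CO(1))\to\CA(I)$, $z\mapsto zh$, where $\CO(1)$ is trivialised over the annulus. The pullback of $\delta^*\CL_\theta$ is associated with the torsor $\{(z,y):y\in B_I,\ \delta y=\delta(zf)\}$. Here $zf-y$ is a global section of $\CO(x)$ with the same polar part as $zf$. So this covector is the pullback of
\[0\to\CO\to\CO(x)\to\CO(x)|_x\to0\]
along the map $\CO(1)\to\CO(x)|_x$ given by $f$. It splits only if this map lies in the image of $Hom(\CO(1),\CO(x))\cong\Qp$. After multiplying $h$ by a function, we may assume it does not split.

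By Lemma \ref{lem_balls}.2, the pullback of $\delta^*\CL_\theta$ is then non-trivial on an open ball. The ball is bounded, so this persists if $h$ is replaced by a close approximation defined near $s$. Conclude by Lemma \ref{lem_phase} and Proposition \ref{prop_chart}.3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}.4]
The set of modifications of points of $SS(\CF)$ is closed, because $h_2$ is proper. Let $(\CE,\theta)$ be an $S$-point of its complement. We must show that it is non-characteristic for $T_\sigma\CF$.

Let $\Gr=\Hk\times_{h_2,\Bun_G}S$, with universal modification $\CE'$. We have $\CE'|_Z=\CE|_Z$, so the Banach sheaf $V$ and the local system $\CL_\theta$ are the same for both bundles. Cover $\Gr$ by a strictly totally disconnected space. At each of its points, either $\theta$ has a pole on $\CE'$, or $(\CE',\theta)$ is a Higgs bundle outside $SS(\CF)$. By Lemmas \ref{lem_pole} and \ref{lem_spread}.1 and quasi-compactness, $(\CE',\theta)$ is non-characteristic for $\CF$ over $\Gr$, with fixed constants $c,m$.

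Regluing along $Z$ commutes with modification at $x$. So the pullback of $h_2$ along $a$ is the projection $V_m\times_S\Gr\to V_m$. On this product, $h_1$ is the regluing map $a'$ of $\CE'$, and $\CS_\sigma$ is pulled back from $\Gr$. Let $\lambda=q^{-n-c}$, $T\to V_m/V_n$ and $\CG\in D(T)$. By adjunction and universal local acyclicity (\cite[IV.2.19]{FS}), on the fibre over $T$ we have
\[RHom(a^*T_\sigma\CF\otimes\CL_{\lambda\theta},\ \CG)\simeq RHom(a'^*\CF\otimes\CL_{\lambda\theta},\ \mathbb D_{\Gr/S}(\CS_\sigma)\otimes\CG).\]
The second argument on the right is pulled back from $T\times_S\Gr$. So the right side vanishes.
\end{proof}

Stalks of Hecke operators compute the cohomology of moduli spaces of local shtukas (\cite[\S IX.3]{FS}). The following corollary bounds the wave front sets that occur there.

\begin{corollary}
Let $O\subseteq\fg^*$ be a closed $G$-stable cone. The sheaves whose singular support consists of Higgs fields with values in $O$ form a thick subcategory of $D(\Bun_G)$ stable under all Hecke operators. For such a sheaf $\CF$ and every basic $b$, the wave front set of $(T_\sigma\CF)_b$ lies in the corresponding cone of $\fg_b^*$.
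\end{corollary}

\begin{proof}
Whether a Higgs field takes values in $O$ can be tested away from $x$. Apply Theorem \ref{thm_main}.4 and \ref{thm_main}.2.
\end{proof}

\section{Questions}\label{sec_open}

\begin{question}[Comparison]
Is $SS(\CF)=SS_\phi(\CF)$ for every Zariski-constructible $\CF$? We have proved one inclusion in general, and equality only for algebraic sheaves.
\end{question}

\begin{question}[Characteristic cycles]
Does a sheaf on $\Bun_G$ with stalks of finite length have a characteristic cycle? Over the semistable locus, its multiplicities should be related to the coefficients $c_O$ of the local character expansion.
\end{question}

\begin{question}[Coefficients]
We have worked with torsion coefficients. Does Theorem \ref{thm_main} hold for the category $D_{\mathrm{lis}}(\Bun_G,\overline{\mathbf Q}_\ell)$ of \cite{FS}?
\end{question}

\end{document}
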